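\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}\newcommand{\V}{\mathbb V}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}\newcommand{\cP}{\mathcal P}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}\newcommand{\dDen}{\partial\mathrm{Den}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\Def}{Def}

\begin{document}
\title{The Kudla--Rapoport formula in arbitrary signature}
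\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
The Kudla--Rapoport formula, proved by Li and Zhang, computes intersection numbers of special cycles for unitary groups of signature $(1,n-1)$. We formulate and prove it in every signature, at an odd inert prime. On the moduli space of polarized abelian varieties of signature $(r,s)$, the isogenies onto $p$-principally polarized abelian varieties of signature $(r\pm1,s\mp1)$ define two divisors. Their sum is the special fiber, weighted by the derivative of a hermitian representation density. We deduce a closed formula for the intersection multiplicity of a special homomorphism, with irreducible characteristic polynomial, between two Rapoport--Zink spaces of neighboring signatures.

\section{Introduction}

Kudla and Rapoport conjectured in \cite{KR} that the intersection number of $n$ special divisors on the unramified Rapoport--Zink space of signature $(1,n-1)$ is the derivative of a representation density. Terstiege \cite{Te} proved this for $n=3$, and Li and Zhang \cite{LZ} for all $n$. The formula has since been carried over to ramified primes \cite{LL,HLSY} and to parahoric levels \cite{Lu}, always in signature $(1,n-1)$.

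Special cycles exist in every signature $(r,s)$, but the direct generalization fails for reasons of dimension. Each special homomorphism imposes $r$ conditions, so $n=r+s$ of them cut out a locus of expected dimension $1-r^2$.

We use a different reading of the conjecture. A basis of special homomorphisms is a single isogeny from an object of signature $(0,n)$ to an object of signature $(1,n-1)$. The source happens to be rigid. If the source has any signature and is allowed to move, then the isogenies which shift the signature by one always have the dimension of a divisor. We show that the same derivative computes this divisor.

Here are the precise statements. Let $p$ be odd, let $O=\Z_{p^2}$, $\F=\bar\F_p$ and $W=W(\F)$, and let $K$ be an imaginary quadratic field in which $p$ is inert. Let $\cM_d=\cM_d(r,s)$ be the moduli stack over $W$ of abelian schemes with an $O_K$-action of signature $(r,s)$ and a compatible polarization whose degree has $p$-adic valuation $2d$. On the generic fiber, the Tate module is an integral hermitian $O$-lattice $L$ with $L^\vee/L$ of length $d$. Let $\cM(L)$ be the closure of the locus where it is isometric to a given $L$.

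For $d$ odd, put $\dDen(L)=\alpha_p'(1_n,L)/\alpha_p(1_n,1_n)$, in the notation of \cite{KR}. All we need about this number is the formula of Cho--Yamauchi type, \cite{CY}, \cite[\S3.5]{LZ},
\begin{equation}\label{CY}
\dDen(L)=\sum_{L\subset L'\subset L'^\vee}\m(t(L')),\qquad \m(t)=\prod_{i=1}^{t-1}(1-(-p)^i),
\end{equation}
where $t(L')$ is the minimal number of generators of $L'^\vee/L'$.

Let $\cZ_d^\pm$ be the stack of $O_K$-linear isogenies $B\to A$ of degree $p^d$, where $B$ has signature $(r,s)$ and $A$ lies in $\cM_0(r\pm1,s\mp1)$. It is supported in characteristic $p$. Pulling back the polarization gives a projective morphism $\pi:\cZ^\pm_d\to\cM_d(r,s)$. Deformation theory gives $\cZ_d^\pm$ a virtual fundamental class of dimension $rs$, cf.\ section 2.

\begin{theo}\label{A}
The stack $\cM_d(r,s)$ is a local complete intersection, flat of relative dimension $rs$ over $W$. For $d$ odd, there is an equality of cycles on its special fiber,
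$$\pi_*[\cZ_d^+]^{\rm vir}+\pi_*[\cZ_d^-]^{\rm vir}=\sum_L\dDen(L)\,[\cM(L)\otimes_W\F].$$
\end{theo}

Suppose that $r=0$. Then $\cM_d$ is \'etale over $W$, $\cZ^-_d$ is empty, and the fiber of $\cZ_d^+$ over a $W$-point of type $L$ is the special cycle $\cZ(L)$ of \cite{KR}. The theorem then says that the $n$ divisors defining $\cZ(L)$ have intersection number $\dDen(L)$. This is \cite[Theorem 1.2.1]{LZ}. We call $rs=0$ the {\it definite case}, and we use it in the proof.

Theorem \ref{A} also yields intersection numbers. Let $\X_r$ be a supersingular principally polarized $p$-divisible group with $O$-action of signature $(r,n-r)$. Let $\cN_r$ be its Rapoport--Zink space, with framings that preserve the polarization. For $x\in\Hom_O(\X_{r-1},\X_r)\otimes\Q$, let
$$\cZ(x)\subset\cN_{r-1}\times_W\cN_r$$
be the locus where $x$ lifts to a homomorphism. The number of its equations equals the dimension of the product. When it is proper, let ${\rm Int}(x)$ be the degree of its virtual class.

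\begin{theo}\label{B}
Suppose that the characteristic polynomial $\chi\in\Q_p[t]$ of $x^*x$, of degree $n$, is irreducible. Let $\gamma$ be a self-adjoint endomorphism with characteristic polynomial $\chi$ of the split hermitian space $(V,h)$ of dimension $n$. Then $\cZ(x)$ is a proper scheme, and
$${\rm Int}(x)=\binom{n-1}{r-1}\sum_{L}\dDen(L_\gamma).$$
Here $L$ runs over the self-dual lattices in $V$ with $\gamma L\subset L$, and $L_\gamma$ is $L$ with the form $h(\gamma\,\cdot\,,\cdot)$.
\end{theo}

Thus the signature enters only through a binomial coefficient. The pair ${\rm U}(r-1,s+1)\times{\rm U}(r,s)\subset{\rm U}(2r-1,2s+1)$ is a special pair in the sense of W.~Zhang \cite{Z}, and ${\rm Int}(x)$ is the Lie algebra version of its local intersection problem. For $r=1$, the relevance of the Kudla--Rapoport formula to that problem is noted in \cite[\S1.1]{LZ}.

Both theorems rest on a formula which involves no polarizations. Cycles on moduli spaces of isogenies of $p$-divisible groups with $O$-action can be composed. Let $\Phi$ be the fundamental cycle of the isogenies which preserve the signature, and let $\Psi$ be that of the isogenies which shift it by $\pm(1,-1)$. The second space is highly non-reduced. Let
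\begin{equation}\label{Ydef}
\cY_k=\sum_C(-1)^{k+1+\dim\Lie H_C}\,[C],
\end{equation}
where $C$ runs over its reduced components whose generic kernel $H_C$ has order $p^{2k+1}$ and is killed by $p$.

\begin{theo}\label{C}
One has $\displaystyle \Psi=\Phi\cdot\Phi\cdot\sum_{k\ge0}p^{k^2}\cY_k$.
\end{theo}

In rank one this is Gross's theorem that the $(2k+1)$-st power of a uniformizer lifts exactly modulo $p^{k+1}$. The key point in general is that $\Phi^{-1}\Psi$ is pulled back from the space of homomorphisms modulo $p$, whose components can be listed.

Our results concern a finite prime and the base field $\Q_p$. We prove nothing about archimedean terms or about modularity in higher signature.

The paper is organized as follows. Section 2 sets up the cycles, and section 3 computes dimensions. In section 4 we show that $\Phi^{-2}\Psi$ involves only kernels killed by $p$, and in section 5 we study such kernels. Theorems \ref{A} and \ref{C} are proved together in section 6, and Theorem \ref{B} in section 7.

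Several ideas are borrowed. Isogenies which change the signature are the exotic Hecke correspondences of \cite{HTX,XZ}, where their reduced or perfect structure is studied; our dimension bound parallels that of \cite{XZ}. The flatness of $\cM_d$ is a unitary analogue of a theorem of Norman and Oort \cite{NO}. Special cycles are treated as spaces of Lagrangian subobjects, over function fields, in \cite{FYZ}. Theorem \ref{supp} is modeled on Tamagawa's inversion formula in the Hecke algebra and on Rezk's Koszul property for subgroups of one-dimensional formal groups \cite{Re}. The duality in section 6 plays the role of the uncertainty principle in \cite{LZ}.

\section{Moduli spaces and cycles}

\subsection{The moduli spaces}
An {\it $O$-group of rank $n$} is a $p$-divisible group $X$ of height $2n$ with an action of $O$. Homomorphisms and subgroups are always compatible with $O$. The covariant Dieudonn\'e crystal, its Hodge filtration $\Fil X$ and the quotient $\Lie X$ are graded by $\Z/2$. The {\it signature} of $X$ is $\nu=(\nu_0,\nu_1)$, where $\nu_i=\rk\Lie_iX$. We do not require $\nu_0+\nu_1=n$. The signatures $(n,0)$ and $(0,n)$ are called {\it definite}.

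We give $X^\vee$ the conjugate action. Put $\delta(\nu)=\sum_i\nu_i(n-\nu_i)$ and
$$N(X,X')=\bigoplus_i\Hom(\Fil_iX,\Lie_iX').$$
If $X$ and $X'$ are isogenous, then $\nu'=\nu+(j,-j)$ for an integer $j$, the {\it shift}. It has the parity of the exponent of the degree. Writing $\delta,\delta'$ for $\delta(\nu),\delta(\nu')$, we have
\begin{equation}\label{rank}
\rk N(X,X')=\tfrac12(\delta+\delta')+j^2.
\end{equation}

To have algebraic parameter spaces, choose an imaginary quadratic field $K'$ in which $p$ splits. Consider abelian schemes of dimension $2n$ with an action of $O_K\otimes O_{K'}$ and a compatible polarization of degree prime to $p$. Their $p$-divisible groups have the form $X\times X^\vee$. Let $\cS(\nu)$ be their moduli stack over $W$, with $X$ of signature $\nu$. By Serre--Tate, its completion at an $\F$-point is the deformation space $\Def(X)$. It is therefore smooth of relative dimension $\delta(\nu)$. We name its points by their $O$-groups.

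Conjugation on $K'$ gives an involution $X\mapsto X^\vee$ of $\cS=\coprod\cS(\nu)$. There is a morphism $\cM_d\to\cS$, $(X,\lambda)\mapsto X$, obtained by modifying $B\otimes O_{K'}$ by the isogeny $1\times\lambda$. For $d=0$ it is invariant under the involution.

Every $O$-group over $\F$ occurs in $\cS$, and every principally polarized one occurs in $\cM_0$, by \cite[Theorem 1.6]{VW}. Hence every polarized $O$-group occurs in some $\cM_d$. Indeed, a simple finite group scheme with $O$-action is \'etale, multiplicative or $\alpha_p$, and is never isomorphic to its conjugate dual. So a maximal isotropic subgroup of $\ker\lambda$ is Lagrangian.

An isogeny from or to the $O$-group of a point of $\cS$ determines a new point of $\cS$. Let $\cI_d(\nu,\nu')$ be the stack of such isogenies $X\to X'$ of degree $p^d$. It is projective over $\cS(\nu)$ and over $\cS(\nu')$, and unramified over their product. Let $\cP\subset\cI$ be the closed substack where the kernel is killed by $p$. For $h$ in $\cP$, put $h'=ph^{-1}$.

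\subsection{Virtual classes}\label{virt}
Cycles have rational coefficients, and we use intersection theory over $W$ as in \cite[Ch.~20]{Fu} and \cite{Vi}. Let $Z\to A$ be unramified. An {\it obstruction bundle} is a vector bundle $N$ on $Z$ together with a surjection from $N^\vee$ onto the conormal sheaf. It defines a refined Gysin map. This map sends a variety $A'\to A$ to the part of dimension $\dim A'-\rk N$ of
$$c(N)\cap s(Z\times_AA',A').$$
These maps commute with proper push-forward, with flat pull-back and with each other, \cite{Fu,Ma}.

If $A$ is smooth over $T$, we obtain the {\it virtual class} of $Z$ over any cycle on $T$. By the formula, it depends only on $Z\to T$, on the cycle, and on the {\it virtual tangent class} $T_{A/T}-N\in K^0(Z)$, cf.\ \cite[Example 4.2.6]{Fu} and \cite{Si}. We use two consequences.

First, the virtual class is defined globally as soon as the virtual tangent class is, and it can be computed in any formally smooth formal ambient space. Second, it is compatible with pull-back along a flat local complete intersection morphism $Z'\to Z$, provided the virtual tangent classes differ by that of the morphism. (The equations of $Z'$ over $Z$ remain a regular sequence on the normal cone, by flatness.)

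By Grothendieck--Messing theory, $N(X,X')$ is an obstruction bundle for $\cI\to\cS\times\cS$. The degree zero summand of $N(X,X^\vee)$, of rank $rs$, is one for $\cM_d\to\cS$.

\subsection{Composition}
For classes $c,c'$ on $\cI$, let $c\cdot c'$ be their refined intersection over the smooth stack $\cS$, pushed forward by composition of isogenies. The first isogeny is the one in $c$. This product is associative. In the same way, classes on $\cI$ act from the left on classes on $\coprod\cM_d$, by pulling back polarizations. We put
$$\Phi=\sum_{d,\nu}[\cI_d(\nu,\nu)],\qquad \Psi=\sum_{d,\nu,\pm}[\cI_d(\nu,\nu\pm(1,-1))].$$
These are formal sums graded by $d$, and $\Phi$ is invertible. Since $\cZ^\pm_d=\cI_d\times_\cS\cM_0$, we define $[\cZ_d^\pm]^{\rm vir}$ by the obstruction bundle $N(X,X')$ for $\cZ_d^\pm\to\cS\times\cM_0$.

For a function $g$ of $L^\vee/L$, put $[g]=\sum_L g(L)[\cM(L)]$. Let $\spe$ denote intersection with the special fiber.

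\section{Structure of the moduli spaces}

Let $x:X\to X'$ be an isogeny over $\F$. Let $D\to D'$ be the map of Dieudonn\'e modules and $Q=Q_0\oplus Q_1$ its cokernel. Let $\Lambda\subset M_2(W)$ be the order of matrices which are upper triangular modulo $p$. After a Frobenius twist, the maps $V:D_{i+1}\to D_i$ and $F:D_i\to D_{i+1}$ make $D_{i+1}\oplus D_i$ a projective $\Lambda$-module $P_i$. To give $P_i$ is to give $D_i$ together with $\Fil_iX$.

The module $M_i=P_i'/P_i$ is a direct sum of uniserial modules, which we call {\it strings}. A string of odd length has one composition factor more in one of $Q_0,Q_1$ than in the other.

\begin{prop}\label{dim}
{\rm (i)} The special fiber of $\cI_d(\nu,\nu')$ has dimension at most $\frac12(\delta+\delta')$. For shift $0$ or $\pm1$, equality holds on every component and $\cI_d(\nu,\nu')$ is a local complete intersection. For shift $0$ it is flat.

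{\rm (ii)} The stack $\cM_d(r,s)$ is a flat local complete intersection of relative dimension $rs$. At a general point of each component of its special fiber, the module $M_0$ attached to $\lambda$ has no strings of odd length.
\end{prop}

\begin{proof}
The automorphism group of the map $x_i:D_i\to D'_i$ acts on the compatible pairs $(\Fil_i,\Fil'_i)$. Pairs with isomorphic $M_i$ are conjugate, so there are finitely many orbits. The ring $\End(x_i)$ maps onto $\End(Q_i)$ with kernel $\Hom(D'_i,D_i)$. The subring preserving the pair maps onto $\End(M_i)$ with kernel $\Hom(P'_i,P_i)$. Writing $\ell$ for length, the orbit $\omega_i$ therefore has dimension
$$\dim\omega_i=(n-\nu'_i)\nu_i+\ell\End(Q_i)-\ell\End(M_i).$$

Let $a_l$ and $b_l$ count the strings of $M_i$ of odd length $l$ whose excess lies in $Q_0$, resp.\ $Q_1$. For strings $S,S'$ with $\ell S\le\ell S'$, the lengths of $\Hom(S',S)$ and $\Hom(S,S')$ are the multiplicities in $S$ of the top and of the socle of $S'$. Summing over pairs of strings gives
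$$2\,\ell\End(M_i)=\ell\End(Q_0)+\ell\End(Q_1)+j^2+2\sum_la_lb_l ,$$
since $\sum_l(a_l-b_l)=\ell Q_0-\ell Q_1=\pm j$. By \eqref{rank}, $\dim\omega_0+\dim\omega_1\le\frac12(\delta+\delta')$.

Now let $T$ be a smooth variety, unramified over the special fiber of $\cI$. Shrink $T$ so that, on a smooth $p$-adic lift, each $x_i$ is a constant diagonal matrix in suitable bases. As $x_i$ is horizontal, the connection then has coefficients in $\End(x_i)$. Shrink again so that the Hodge filtrations lie in fixed orbits $\omega_i$. The Kodaira--Spencer map is then tangent to $\omega_0\times\omega_1$. It is injective, so $\dim T\le\dim\omega_0+\dim\omega_1$.

Locally, $\cI$ is cut out of a regular scheme of dimension $\delta+\delta'+1$ by $\rk N(X,X')$ equations. Its generic fiber is finite \'etale over $\cS$ if $j=0$, and empty otherwise. This proves (i).

For (ii), take $x=\lambda$. The pair in $\omega_0$ already determines $\Fil X$. Also $Q_0\simeq Q_1$ by duality. The number of cyclic summands of length at least $m$ in $Q_0$ exceeds that in $Q_1$ by $a_{2m-1}-b_{2m-1}$, so $a_l=b_l$ for all $l$. Hence $\dim T\le rs-\sum a_l^2$. Since $\cM_d$ is locally cut out of a regular scheme of dimension $2rs+1$ by $rs$ equations, (ii) follows.
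\end{proof}

Consequently, the left side of Theorem \ref{A} is the degree $d$ part of $\Psi\cdot[\cM_0]$. A product of factors $\Phi^{\pm1}$ and at most one factor $\Psi$ has the dimension of $\cI$, so it is a well defined cycle. Identities among cycles of top dimension on the flat stacks can be checked on the generic fiber. This gives
\begin{equation}\label{hecke}
\Phi\cdot[g]=[\Phi g],\qquad \Phi\cdot\spe[g]=\spe[\Phi g],\qquad (\Phi g)(L)=\sum_{L\subset L'\subset L'^\vee}g(L').
\end{equation}
It also shows that $\Phi^{-1}$ is the closure of the generic fiber of $\cP$, weighted by the M\"obius function of the kernel. This function is $\mu((O/p)^i)=(-1)^ip^{i(i-1)}$, and it vanishes on modules not killed by $p$. In this notation, \eqref{CY} reads $\dDen=\Phi\m$.

The {\it germ} of a cycle at an $\F$-point is its pull-back to the complete local ring. Call two $\F$-points of $\cI$ {\it equivalent} if their kernels are isomorphic. Call two $\F$-points of $\cM_d$ equivalent if the kernels of their polarizations are isometric. The ranks and signatures may differ.

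\begin{lem}\label{local}
For two equivalent points there is a complete local ring, formally smooth over both complete local rings, over which the two universal kernels become isomorphic, resp.\ isometric. Over this ring the two germs of $\Phi^a\Psi\Phi^b$ agree for all $a,b\in\Z$. In the polarized case, the same holds for $\Psi\cdot[\cM_0]$ and for $\spe[g]$.
\end{lem}

\begin{proof}
Let $X\to X'$ and $X_1\to X'_1$ have kernel $H$, and put $U=(X\times X_1)/H$. The first isogeny factors as $X\hookrightarrow U\twoheadrightarrow X'$, where the second map has $p$-divisible kernel. Conversely, such a factorization gives back $X_1$ as this kernel and $X_1'$ as $U/X$. Take the deformation ring of the factorization.

Given a lift of $X\to X'$ to a square-zero thickening, to lift the factorization is to lift $\Fil U$ to a direct summand between $\Fil X$ and the preimage of $\Fil X'$. This is unobstructed, and the situation is symmetric. In the polarized case, glue along an anti-isometry, which exists because $-1$ is a norm. Then $U$ is principally polarized, and the same argument applies to $\Fil_0U$.

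For $a,b\ge0$, the cycle $\Phi^a\Psi\Phi^b$ is the push-forward of the virtual class of a scheme of chains $X_0\to\dots\to X_m$, that is, of flags in the kernel. Its virtual tangent class, minus that of $\cI$, is
\begin{equation}\label{tan}
\sum_{0<i<m}\Hom_O(\Fil X_i-\Fil X_{i-1},\ \Lie X_i-\Lie X_m).
\end{equation}
The differences here are, up to sign, the classes of the Lie complexes of subquotients of the kernel and the co-Lie complexes of their duals. So \eqref{tan} depends only on the flag, and \ref{virt} applies. In each degree the cycle is polynomial in $a$ and $b$, which gives the general case.

Likewise, $\cZ^\pm_d$ is a scheme of Lagrangian subgroups of $\ker\lambda$. Its virtual tangent class, minus that of $\cM_d$, is $(\Fil_0X'-\Fil_0X)^\vee\otimes(\Fil_1X'-\Fil_1X)^\vee$. Finally, $[g]$ is defined by the generic fiber of $\ker\lambda$.
\end{proof}

\begin{lem}\label{minrank}
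A general point of a component of $\cM_d\otimes\F$ is equivalent to a point of rank $l\le d$. If $l=d$, then $\ker\lambda$ is the $p$-torsion of an $O$-group.
\end{lem}

\begin{proof}
By Proposition \ref{dim}, $M_0$ is a sum of $l$ strings of even length, with total length $2d$. Choose a minimal projective presentation $P_0\to P'_0$ of $M_0$. Its two components are minimal presentations, of rank $l$, of $Q_0$ and of $Q_1$. Call the first one $D_0\to D'_0$.

Let $D_1\to D_1'$ be its transpose. The pairing on $Q$ identifies $D_1'/D_1$ with $Q_1$. Lift this identification to an isomorphism of $D_1\to D_1'$ with the second presentation. This defines $V$ on $D_1$ and $D'_1$, and $F$ on $D_0$ and $D_0'$. Duality defines the remaining maps. We obtain a polarized Dieudonn\'e module of rank $l$ with the given kernel. If $l=d$, all strings have length two, and its polarization is $p$ times a principal one.
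\end{proof}

Let ${\rm BT}_1(\nu)$ be the stack of $1$-truncated $O$-groups of signature $\nu$. The morphism $\cS(\nu)\to{\rm BT}_1(\nu)$ is smooth, \cite{W2}.

\begin{lem}\label{irred}
Let $I$ be a finite group scheme with $O$-action over an algebraically closed field of characteristic $p$. The stack of surjections $G\to I$, with $G$ in ${\rm BT}_1(\nu)$, is empty or irreducible.
\end{lem}

\begin{proof}
Fix graded vector spaces $\bar D\to\bar Q$, with the map surjective, where $\bar Q$ is the Dieudonn\'e module of $I$. The graded automorphisms of $\bar D$ over $\bar Q$ form a connected group. We must choose, independently for $i=0,1$, a structure of projective $\Lambda/p$-module of prescribed type on $\bar D$ which lifts the one on $\bar Q$. Two surjections from a projective module onto the same module differ by an automorphism. So each of the two sets of choices is a single orbit of this connected group.
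\end{proof}

\section{Homomorphisms modulo $p$}

Put $\Theta=\Phi^{-2}\Psi$, and let $\Theta_k$ be its part of degree $2k+1$.

\begin{theo}\label{supp}
The cycle $\Theta$ is supported on $\cP$.
\end{theo}

\begin{proof}
Fix $\nu,\nu'$ with shift $\pm1$. Over $\cS(\nu)\times\cS(\nu')$, let $\cX$ be the affine scheme of homomorphisms $\xi:X[p]\to X'$. We use two stacks which are projective over $\cX$:
\begin{align*}
\cX^L&=\{(\xi,\ h:X\to X_1\text{ in }\cP)\mid \xi(\ker h)=0\},\\
\cX^R&=\{(\xi,\ h:X_1\to X'\text{ in }\cP)\mid h'\xi=0\}.
\end{align*}

{\it Step 1: local equations.} Push out $0\to X[p]\to X\to X\to0$ along $\xi$. This identifies $\xi$ with an extension $0\to X'\to C\to X\to0$ together with a homomorphism $\sigma:X\to C$ which lifts $p$. At an $\F$-point of $\cX$, let $\cE$ be the deformation space of the extension alone. It is formally smooth over $\Def(X)\times\Def(X')$, with relative tangent bundle $N(X,X')$. The completion of $\cX$ is the locus in $\cE$ where $\sigma$ lifts.

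Inside $\cP\times_\cS\cE$, the stack $\cX^L$ is the locus where $\sigma h^{-1}:X_1\to C$ is a homomorphism. Its composite with $C\to X$ is $h'$, which always lifts, so $N(X_1,X')$ is an obstruction bundle. Similarly, $\cX^R$ is the locus where $h':X'\to X_1$ extends to a homomorphism $C\to X_1$ killing $\sigma$. It has obstruction bundle $N(X,X_1)$.

By \ref{virt}, a cycle $c$ on $\cP$ therefore gives virtual classes on $\cX^L$ and $\cX^R$. Let $\mathsf L(c)$ and $\mathsf R(c)$ be their push-forwards to $\cX$. We use $\mathsf L(c)$ for $c=\Phi^{-1}$, and $\mathsf R(c)$ for $c$ of dimension $\frac12(\delta+\delta')$ on $\cP(\nu,\nu')$. By \eqref{rank}, these classes have dimension $\delta+\delta'+1$.

Suppose that our $\F$-point is the restriction of an isogeny $x$. Then $C$ is split, with $\sigma=(x,p)$. The split deformations form a section $0$ of $\cE$. Along this section, the equations of $\cX$, $\cX^L$ and $\cX^R$ say that $x$, $xh^{-1}$ and $h^{-1}x$ respectively are homomorphisms, with the same obstruction bundles. Since Gysin maps commute, we get identities of germs at $x\in\cI$,
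\begin{equation}\label{pull}
0^!\,\mathsf L(\Phi^{-1})=\Phi^{-1}\cdot\Psi,\qquad 0^!\,\mathsf R(c)=\Phi\cdot c .
\end{equation}

{\it Step 2: the special fiber of $\cX$.} Let $\cX^\circ\subset\cX^R$ be the open substack where $\xi$ maps onto $\ker h'$. Then $\cX^\circ\to\cX$ is a monomorphism, and it is bijective on geometric points.

On $\cX^\circ$ the map $C\to X_1$ has $p$-divisible kernel. Given a lift of $h$, to lift a point of $\cX^\circ$ is therefore to lift $\Fil C$ between $\Fil X'$ and the preimage of $\Fil X_1$. So $\cX^\circ\to\cP$ is smooth, of relative dimension $\delta+\rk N(X,X')-\rk N(X,X_1)$.

Let $j_1$ be the shift from $X$ to $X_1$. By \eqref{rank} and Proposition \ref{dim}, the corresponding part of $\cX^\circ\otimes\F$ has dimension at most $\delta+\delta'+1-j_1^2$. Thus $\dim\cX=\delta+\delta'+1$, and the classes of Step 1 are cycles. Every vertical component of this dimension dominates a component of $\cP(\nu,\nu')$ of dimension $\frac12(\delta+\delta')$.

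{\it Step 3: the horizontal part.} On the generic fiber, M\"obius inversion shows that $\mathsf L(\Phi^{-1})$ is the locus where $\xi$ is an isomorphism onto $X'[p]$. The closure of this locus misses the special fiber. Otherwise there would be a map $X[p]\to X'[p]$ over a finite extension of $W$ which is generically an isomorphism. The two groups have the same discriminant, since $X$ and $X'$ have the same height and dimension, \cite{Ta}. So the map would be an isomorphism, which is impossible because $\nu\ne\nu'$.

{\it Step 4: the vertical part.} The stacks above, their relative virtual tangent classes and the cycle $\Phi^{-1}$ depend on $X$ only through $X[p]$. So $\mathsf L(\Phi^{-1})$ and $\mathsf R(c)$ are pulled back from the corresponding stack with ${\rm BT}_1(\nu)$ in place of $\cS(\nu)$. There the smooth map $\cX^\circ\to\cP$ has irreducible fibers, by Lemma \ref{irred}.

Hence each vertical component of top dimension is the unique one, $\cX_C$ say, which dominates a certain component $C$ of $\cP(\nu,\nu')$. Moreover, $\mathsf R(C)$ is $[\cX_C]$ plus components on which the image of $\xi$ has smaller order. By descending induction on this order, the vertical part of $\mathsf L(\Phi^{-1})$ equals $\mathsf R(c)$ for some cycle $c$ on $\cP$.

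By Step 3 and \eqref{pull}, $\Phi^{-1}\Psi=\Phi\cdot c$. Thus $\Theta=c$.
\end{proof}

\section{Isogenies with kernel killed by $p$}

In this section the shift is $\pm1$. Call a finite group scheme {\it mixed} if it has a nonzero \'etale quotient or a nonzero multiplicative subgroup. This is an open condition.

\begin{lem}\label{P}
The stack $\cP_{2k+1}(\nu,\nu')$ is killed by $p$ and generically reduced, and its components are components of $\cI$. Let $h:X\to X'$ be a general point of a component, with kernel $H$. Then
\begin{equation}\label{signs}
\dim\Lie H+\dim\Lie\ker h'=\dim X+1,\qquad\dim\Lie H+\dim\Lie H^\vee=2k+2 .
\end{equation}
Either $H$ is mixed, or $h$ is equivalent to a point of rank $k+1$ whose source or target is definite.
\end{lem}

\begin{proof}
The maps $h,h'$ make the two Dieudonn\'e crystals a lattice chain. By the theory of local models \cite[Ch.~3]{RZ}, $\cP$ is smoothly equivalent to the product, over $i=0,1$, of the schemes of pairs $(\Lie_ih,\Lie_ih')$. These are pairs of matrices $\alpha,\beta$ of sizes $m\times(m+1)$ and $(m+1)\times m$, with $\alpha\beta=p$ and $\beta\alpha=p$.

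Comparing traces gives $p=0$. The pairs with $\rk\alpha+\rk\beta=m$ are dense, and splitting off invertible blocks shows that they are smooth points over $\F$. This gives the first formula in \eqref{signs}.

At such a point, the complex formed by $h,h'$ on the Lie algebras has one-dimensional homology at $X$ and at $X'$. The same then holds on the Hodge filtrations, because the complex of crystals modulo $p$ is exact. On $Q=\ker(h|D/p)$ we have $\ker F=\ker(h|\Fil X)$ and ${\rm im}\,V=h'(\Fil X')$. So $\rk F+\rk V=2k$ on $Q$, which gives the second formula.

It follows that each $M_i$ has $k$ strings of length two and one of length one. The latter lies in the larger of $Q_0,Q_1$. Adjoin to the smaller one a vector $w$ such that $Fw$ and $Vw$ span these two short strings. The result is the Dieudonn\'e module of a $1$-truncated $O$-group of rank $k+1$ which contains $H$. So $h$ is equivalent to a point of rank $k+1$.

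In rank $k+1$, the map $h\mapsto h'$ identifies $\cP_{2k+1}$ with $\cI_1$. Its components therefore have the dimension of $\cI$, and by Lemma \ref{local} this holds in every rank.

Finally, in rank $k+1$ a point of $\cP_{2k+1}$ is a quotient $\alpha_p$ of $X[p]$. One such point is given by a supersingular $O$-group of rank one, times any $O$-group $X_0$ of the complementary signature. If this signature is definite, then $X$ or $X'$ is definite. If not, we can choose $X_0$ with an \'etale or multiplicative factor, and then $H$ is mixed. By Lemma \ref{irred}, $H$ is then mixed at the general point of every component.
\end{proof}

By \eqref{signs}, the cycle $\cY_k$ is invariant under $h\mapsto h^\vee$. If $\nu_0+\nu_1=n$, then $h\mapsto h'$ carries $\cY_k$ to $\cY_{n-1-k}$.

\begin{lem}\label{mixed}
Let $C$ be a component of $\cI_{2k+1}$ whose general kernel is mixed.

{\rm (i)} The coefficient of $C$ in $\Phi^{-1}\Psi$ is zero.

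{\rm (ii)} If $\Theta_i=p^{i^2}\cY_i$ for all $i<k$, then $C$ has the same coefficient in $\Theta_k$ and in $p^{k^2}\cY_k$.
\end{lem}

\begin{proof}
Let $z$ be a general point of $C$, with kernel $H$. Suppose first that $H^{\rm et}\ne0$, and let $z^0:X^0\to X'^0$ be the induced isogeny of identity components. The germs of $\cI$ at $z$ and at $z^0$ are irreducible. So the germ at $z$ of a cycle $c$ of top dimension is $e_z(c)\Psi$ for a number $e_z(c)$, and similarly at $z^0$.

Over $\Def(X)$, a finite flat subgroup of $X$ is given by subgroups $J^0\subset X^0$ and $J^{\rm et}\subset X^{\rm et}$, together with a lift of $J^{\rm et}$ to $X/J^0$. These lifts form a torsor under the finite flat group $\Hom_O(J^{\rm et},X^0/J^0)$, of order $|J^{\rm et}|^{\rk X^0}$.

Hence the scheme of flags in $H$ which induce a given flag in $H^{\rm et}$ is finite flat over the scheme of flags in $H^0$, pulled back to $\Def(X)$. Its degree is $|H^{\rm et}|^{\rk X^0}$, whatever the flag. By \eqref{tan} and \ref{virt}, its virtual class is the flat pull-back. Pushing forward gives
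$$e_z(\Phi^a\Psi\Phi^b)=\zeta_{a+b+1}\,e_{z^0}(\Phi^a\Psi\Phi^b),$$
where $\zeta_m$ counts the flags with $m$ steps in $H^{\rm et}$, repetitions allowed. Both sides are polynomial in $a$ and $b$, and $\zeta_0=0$, $\zeta_{-1}=\mu(H^{\rm et})$. This gives (i).

For (ii) we may assume, by Theorem \ref{supp}, that $pH=0$. Write $H^{\rm et}=(O/p)^i$. The subgroups killed by $p$ correspond to the lifts with values in $X[p]/H^0$. These form a subtorsor of index $|H^0|^i$. So
$$e_z([\cP])=p^{-i(2k-2i+1)}e_{z^0}([\cP]).$$
The sign in \eqref{Ydef} changes by $(-1)^i$ from $z^0$ to $z$, and
$$i(i-1)+(k-i)^2+i(2k-2i+1)=k^2 .$$
This gives (ii).

If $H$ has a multiplicative subgroup, pass to dual isogenies. This reverses products, and we use $a=0$ in place of $b=0$.
\end{proof}

\begin{lem}\label{transpose}
On isogenies of rank $k+1$ and degree $p^{2k+1}$ with definite source, $\Phi^{-2}\Psi=\Psi\Phi^{-2}$.
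\end{lem}

\begin{proof}
Fix the source $X$, which is rigid. The fiber of $\cI_d$ over $X$ is projective of dimension $k$. Let $\mathcal L$ be the summand of $\Lie X'$ in the degree in which $\Lie X$ vanishes. It is a line bundle. For a cycle $c=\sum c_d$, put
$$\deg c=\sum_du^d\int_{c_d|X}c_1(\mathcal L)^k .$$

Let $\phi(u)$ be the generating series for the number of lattices containing $O^{k+1}$ with index $p^d$. Since all definite $O$-groups of a given signature are isomorphic, $\deg(\Phi c)=\phi\deg c$ for the cycles considered here.

On the flat stack $\cI(\nu',\nu')$, the two pull-backs of $\mathcal L$ are isomorphic on the generic fiber. By specialization, the $k$-th powers of their Chern classes agree on the cycle of the special fiber. Hence also $\deg(c\,\Phi)=\phi\deg c$.

So the two cycles in the lemma have the same degree. By Theorem \ref{supp} and duality, both are supported on the fiber of $\cP_{2k+1}$. This fiber is the projective space $\mathbb P^k$ of quotients $\alpha_p$ of $X[p]$. On it, $\mathcal L$ is the tautological quotient up to a Frobenius twist, so it is ample.
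\end{proof}

\section{Representation densities}

We first treat the points which play the role of ordinary points. A polarized $O$-group of signature $(r,s)$ is {\it $\mu$-ordinary} if it is a product of a multiplicative group of rank $m=\min(r,s)$, a definite group of rank $n-2m$, and an \'etale group of rank $m$.

\begin{lem}\label{ord}
Let $(X,\lambda)\in\cM_d(\F)$ be $\mu$-ordinary, with $m>0$, $d$ odd, and $\lambda$ divisible by $p$. Then the germs of $\Phi^{-1}\Psi\cdot[\cM_0]$ and of $\spe[\m]$ at this point are zero.
\end{lem}

\begin{proof}
Every Lagrangian subgroup of $\ker\lambda$ is mixed, so the first germ vanishes by Lemma \ref{mixed}.

Over $\Def(X)$, let $\cE^h$ be the smooth formal group of self-dual extensions of $X$ by $X^\vee$, split over $\F$. Changing the splitting of the trivial extension by $\lambda/p$ gives a section $\epsilon$, and $\lambda$ lifts exactly where $p\epsilon=0$. As in Step 1 of Theorem \ref{supp}, $\cE^h[p]$ is the space of deformations of the zero hermitian form on $X[p]$. On the germ of $\cM_d$, the section $\epsilon$ is $\lambda$ modulo $p$.

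The filtration $X^{\rm mult}\subset X^0\subset X$ lifts to $\Def(X)$, and
$$N(X^{\rm mult},X^\vee)=0=N(X^0,(X^0)^\vee).$$
So $\cE^h[p]$ is the group of forms which vanish on $X^{\rm mult}\times X$ and on $X^0\times X^0$. This group is finite flat over $\Def(X)$, and radicial modulo $p$.

Weight its generic fiber by $\m$ of the corank of the form, and let $\kappa$ be the closure. Then $[\m]=\epsilon^!\kappa$ as germs, by flatness. It therefore suffices to show that $\kappa$ has degree zero over $\Def(X)$, for then $\spe\kappa=0$.

On a geometric generic fiber, our forms are obtained from the zero matrix of size $n-2m$ by adding $m$ times an arbitrary row and its conjugate column, and then adding a radical of dimension $m$. Adding a uniformly random row and column to a hermitian matrix of corank $t$ gives corank $t+1$, $t$ or $t-1$, with probabilities $p^{-2t-1}$, $(p-1)p^{-2t-1}$ and $1-p^{-2t}$. For $i+t\ge2$, the definition of $\m$ gives
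\begin{multline*}
p^{-2t-1}\m(i+t+1)+(p-1)p^{-2t-1}\m(i+t)+(1-p^{-2t})\m(i+t-1)\\
=(1-p^{2i-2})\,\m(i-1+t).
\end{multline*}
Apply this for $i=m,m-1,\dots,1$, undoing the rows from last to first. The final step has $t=n-2m$, which is positive because $d$ is odd. Its factor $1-p^0$ is zero.
\end{proof}

Next we describe a duality. Let $\cM_d^{[2]}\subset\cM_d$ be the closed substack where the $p$-part $G$ of $\ker\lambda$ is killed by $p^2$. There $p^2\lambda$ descends to $B/G$. In rank $n$ this defines an isomorphism
$$\dagger:\cM_d^{[2]}(r,s)\longrightarrow\cM^{[2]}_{2n-d}(r,s),$$
which carries $\cM(L)$ to $\cM(pL^\vee)$.

On isogenies $h$ in $\cP$ with principally polarized target, $\dagger$ is covered by $h\mapsto(h')^\vee$. This map carries $\cY_k$ to $\cY_{n-1-k}$. On targets it is the involution of $\cS$ which fixes $\cM_0\to\cS$. Hence
\begin{equation}\label{dual}
\dagger_*\big(\cY_k\cdot[\cM_0]\big)=\cY_{n-1-k}\cdot[\cM_0].
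\end{equation}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
The first assertion of Theorem \ref{A} is in Proposition \ref{dim}. We prove the two formulas in degree $d=2k+1$, for all ranks and signatures, by induction on $k$.

Put $f=\Phi^{-1}\m=\Phi^{-2}\dDen$. Let $\Delta$ be the degree $d$ part of $\Psi\cdot[\cM_0]-\spe[\dDen]$. The parts of lower degree vanish by induction. By \eqref{hecke}, $\Delta$ is therefore also the degree $d$ part of each of
\begin{equation}\label{three}
\Phi^{-1}\Psi\cdot[\cM_0]-\spe[\m]\qquad\text{and}\qquad\Theta\cdot[\cM_0]-\spe[f].
\end{equation}
We know that $\Delta=0$ in the definite case, by \cite{LZ}, and at the points of Lemma \ref{ord}. Every lattice occurs in the definite case, so Theorem \ref{supp} shows that $f(L)=0$ unless $p^2L^\vee\subset L$.

For $k=0$ we have $\Theta_0=[\cI_1]=\cY_0$. Lemmas \ref{local} and \ref{minrank} reduce the vanishing of $\Delta$ to rank one, which is definite. Now let $k\ge1$.

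{\it Step 1: the leading coefficient.} In rank $k+1$, the only lattice of valuation $d$ with $p^2L^\vee\subset L$ is $L_k={\rm diag}(p^21_k,p)$. By \eqref{dual} and the case $k=0$, in this rank we have
\begin{equation}\label{lead}
\cY_k\cdot[\cM_0]=[\cM(L_k)\otimes\F],\qquad \spe[f]=f(L_k)\,[\cM(L_k)\otimes\F].
\end{equation}

We claim that $f(L_k)=p^{k^2}$. For $k=1$ it equals $\m(2)-\m(1)=p$. For $k\ge2$, take a $\mu$-ordinary point of $\cM(L_k)$ of signature $(1,k)$. All its Lagrangian subgroups are mixed, so near them $\Theta_k=p^{k^2}\cY_k$, by Lemma \ref{mixed}. By Lemma \ref{ord}, $\Delta$ vanishes at this point. Now \eqref{three} and \eqref{lead} give the claim.

{\it Step 2: the cycle $\Theta_k$.} We compare the coefficients in $\Theta_k$ and $p^{k^2}\cY_k$ of a component of $\cP$. If its general kernel is mixed, they agree by Lemma \ref{mixed}. Otherwise, by Lemmas \ref{P} and \ref{local}, we may assume that the rank is $k+1$ and that the source or the target is definite.

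If the source is definite, the fiber of $\cP_d$ is irreducible, so $\Theta_k=c\,\cY_k$ for a constant $c$. The definite case and \eqref{lead} give $c=f(L_k)=p^{k^2}$. If the target is definite, pass to dual isogenies and use Lemma \ref{transpose}. Thus $\Theta_k=p^{k^2}\cY_k$.

{\it Step 3: rank $n<d$.} Both terms of
$$\Delta=p^{k^2}\cY_k\cdot[\cM_0]-\spe[f]$$
are supported on $\cM_d^{[2]}$. Put $k'=n-1-k$, so that $k'<k$. If $k'<0$, then $\cM_d^{[2]}$ is empty.

Otherwise, apply \eqref{dual} in the definite case, where both identities are known. This gives
$$p^{-k^2}f(L)=p^{-k'^2}f(pL^\vee)$$
for every $L$ of rank $n$ and valuation $d$ with $p^2L^\vee\subset L$. This identity does not involve the signature. So in every signature, $\dagger$ carries $\Delta$ to a multiple of the corresponding difference in degree $2k'+1$. That difference is zero by induction.

{\it Step 4: conclusion.} Suppose that some component occurs in $\Delta$. By Lemmas \ref{local} and \ref{minrank} and Step 3, the general kernel on any such component is the $p$-torsion of an $O$-group of rank $d$. By Lemma \ref{local} again, there is such a component in rank $d$. On it, $\lambda$ is $p$ times a $p$-principal polarization. Since it has dimension $rs$, it is a component of $\cM_0\otimes\F$, with the polarization multiplied by $p$.

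The $\mu$-ordinary points are dense in $\cM_0\otimes\F$, by \cite{W1}. At such a point $\Delta$ vanishes, by Lemma \ref{ord} if $rs>0$ and by the definite case if $rs=0$. This is a contradiction.
\end{proof}

\section{Intersection multiplicities}

We now prove Theorem \ref{B}. We may assume that $\chi\in\Z_p[t]$, since otherwise $\cZ(x)$ and the sum are both empty.

Let $\V_r$ be the hermitian space of special homomorphisms into $\X_r$, defined as in \cite{KR}. Its determinant has valuation congruent to $r$ modulo $2$, and quasi-homomorphisms $\X_r\to\X_{r'}$ are linear maps $\V_r\to\V_{r'}$. So $d={\rm ord}\,\chi(0)$ is odd. Hence $E_0=\Q_p[t]/\chi$ has odd residue degree, and $E=E_0\otimes\Q_{p^2}$ is a field.

There are two hermitian lines for $E/E_0$, and their trace forms are the two hermitian spaces of dimension $n$. So each of these spaces carries a self-adjoint $\gamma$ with characteristic polynomial $\chi$, unique up to conjugacy. It follows that ${\rm Int}(x)$, once defined, depends only on $\chi$ and $r$. Call it $I_r$, and put $I_0=0$.

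Fix $r<n$ and such an element $\gamma\in\End(\V_r)$. Choose $x^\pm:\X_r\to\X_{r\pm1}$ with $(x^\pm)^*x^\pm=\gamma$, omitting $x^-$ if $r=0$. Let $\cZ(\gamma)\subset\cN_r$ be the locus where $\gamma$ lifts to an endomorphism.

\begin{lem}\label{CM}
The formal scheme $\cZ(\gamma)$ is the $p$-adic completion of a proper $W$-scheme with reduced generic fiber. Its geometric generic points fall into $\binom nr$ classes. The Tate module identifies each class with the set of $\gamma$-stable self-dual lattices in the split space $(V,\gamma)$.
\end{lem}

\begin{proof}
The locus depends only on the order $\Z_p[\gamma]$. Take $B\in\cM_0(\F)$ with $O$-group $\X_r$. By approximation and Krasner's lemma, a conjugate of this order is generated by a self-adjoint $\gamma'\in\End_{O_K}(B)[1/p]$.

Consider the stack of points of $\cM_0$ with a self-adjoint endomorphism having the characteristic polynomial of $\gamma'$. It is finite over $\cM_0$. Its connected components are proper, because abelian varieties with complex multiplication have potentially good reduction. Its special fiber is supersingular, because $E$ is a field. The centralizer of $\gamma$ in ${\rm U}(\V_r)$ is compact. So by uniformization \cite[Theorem 6.30]{RZ}, the quotient of $\cZ(\gamma)$ by a finite group is open and closed in the completion of this stack. This gives the first assertion.

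The period map of $\cN_r$ is \'etale, and $\gamma$ has $\binom nr$ reduced fixed points on the Grassmannian. Each is weakly admissible, since the maximal destabilizing subisocrystal would be $E$-stable. So each defines a crystalline representation on a hermitian $E$-line. The lattices in this line correspond to $p$-divisible groups over finite extensions of $W$, by \cite{Ki}. The points of $\cZ(\gamma)$ are those for which the lattice is self-dual and $\gamma$-stable.

It remains to see that the hermitian space is split. If not, it contains a lattice of valuation one. Reduce the corresponding group and divide by a Lagrangian $\alpha_p$. This gives a polarized quasi-isogeny between $\X_r$ and $\X_{r\pm1}$, which contradicts the parity of the determinants.
\end{proof}

If $\cZ(\gamma)$ is empty, so are the $\cZ(x^\pm)$. Otherwise, uniformization gives an unramified morphism
$$\varphi:\cZ(\gamma)\longrightarrow\cM_d(r,n-r),\qquad (X,\lambda_X)\longmapsto(X,\lambda_X\gamma).$$
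Formally, it is the base change of the regular immersion into $\cS$ given by the condition that $\lambda_X$ lift. So it has a Gysin map $\varphi^!$ of codimension $rs$.

A point of $\cZ(\gamma)\times_{\cM_d}\cZ_d^\pm$ is a point $X$ of $\cZ(\gamma)$ together with a Lagrangian subgroup $H\subset\ker\gamma$ of shift $\pm1$. Framing $X/H$ by $x^\pm$ identifies this fiber product with $\cZ(x^\pm)$, which is therefore a proper scheme.

Its virtual class is $\varphi^![\cZ_d^\pm]^{\rm vir}$. Indeed, the two classes are obtained by imposing the conditions that $x^\pm$ and $\lambda_X$ lift, in the two possible orders. Passing to the adjoint does not change the cycle or its obstruction bundle, so ${\rm Int}(x^-)=I_r$. Also ${\rm Int}(x^+)=I_{r+1}$.

Apply $\varphi^!$ to Theorem \ref{A} and take degrees. Since $\varphi^!$ commutes with $\spe$, the right side gives the degree of the generic fiber of $\varphi^![\dDen]$. By Lemma \ref{CM},
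$$I_{r+1}+I_r=\binom nr\sum_L\dDen(L_\gamma).$$
Since $I_0=0$, induction on $r$ gives $I_r=\binom{n-1}{r-1}\sum_L\dDen(L_\gamma)$. This proves Theorem \ref{B}.\qed

\begin{thebibliography}{HLSY}
\bibitem[CY]{CY} S. Cho, T. Yamauchi, {\it A reformulation of the Siegel series and intersection numbers}, Math. Ann. 377 (2020).
\bibitem[FYZ]{FYZ} T. Feng, Z. Yun, W. Zhang, {\it Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024).
\bibitem[Fu]{Fu} W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[HLSY]{HLSY} Q. He, C. Li, Y. Shi, T. Yang, {\it A proof of the Kudla--Rapoport conjecture for Kr\"amer models}, Invent. Math. 234 (2023).
\bibitem[HTX]{HTX} D. Helm, Y. Tian, L. Xiao, {\it Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).
\bibitem[Ki]{Ki} M. Kisin, {\it Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, 2006.
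\bibitem[KR]{KR} S. Kudla, M. Rapoport, {\it Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011).
\bibitem[LL]{LL} C. Li, Y. Liu, {\it Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, Forum Math. Pi 10 (2022).
\bibitem[LZ]{LZ} C. Li, W. Zhang, {\it Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Lu]{Lu} Y. Luo, {\it Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.
\bibitem[Ma]{Ma} C. Manolache, {\it Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\bibitem[NO]{NO} P. Norman, F. Oort, {\it Moduli of abelian varieties}, Ann. of Math. 112 (1980).
\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, {\it Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem[Re]{Re} C. Rezk, {\it Rings of power operations for Morava $E$-theories are Koszul}, arXiv:1204.4831.
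\bibitem[Si]{Si} B. Siebert, {\it Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[Ta]{Ta} J. Tate, {\it $p$-divisible groups}, in Proc. Conf. Local Fields (Driebergen), Springer, 1967.
\bibitem[Te]{Te} U. Terstiege, {\it Intersections of special cycles on the Shimura variety for ${\rm GU}(1,2)$}, J. reine angew. Math. 684 (2013).
\bibitem[VW]{VW} E. Viehmann, T. Wedhorn, {\it Ekedahl--Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. 356 (2013).
\bibitem[Vi]{Vi} A. Vistoli, {\it Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\bibitem[W1]{W1} T. Wedhorn, {\it Ordinariness in good reductions of Shimura varieties of PEL-type}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem[W2]{W2} T. Wedhorn, {\it The dimension of Oort strata of Shimura varieties of PEL-type}, in Moduli of abelian varieties, Progr. Math. 195, 2001.
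\bibitem[XZ]{XZ} L. Xiao, X. Zhu, {\it Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Z]{Z} W. Zhang, {\it High dimensional Gross--Zagier formula: a survey}, arXiv:2402.17656.
\end{thebibliography}
\end{document}
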